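\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ud}{\mathrm d}
\newcommand{\Hb}{\bar H}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\begin{center}
{\Large\bf Superfluid or Bose glass: a dichotomy for disordered bosons with contact interaction in one dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the ground state of bosons on a chain with on-site repulsion in a bounded i.i.d.\ potential. This includes the lattice Luttinger--Sy model with impurities of finite strength. Interaction and disorder are arbitrary and stay fixed in the thermodynamic limit. We prove that for almost every chemical potential only two phases are possible. Either the superfluid stiffness $\rho_s$ vanishes, correlations decay exponentially and there is no Bose--Einstein condensation of any type, or the Luttinger parameter $K=\pi\sqrt{2\rho_s\kappa}$ is bounded below by a universal constant. For smooth disorder this holds at every chemical potential below an explicit threshold. In that case we also show that the compressibility $\kappa$ is continuous, that the superfluid phase is closed, and that the stiffness jumps at every point of the superfluid--insulator transition.
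\end{abstract}

\section{Introduction}
The ground state of a Bose gas can be ordered in two senses. It shows Bose--Einstein condensation (BEC) if a positive fraction of the particles occupies one single-particle state or, in the generalized sense, an arbitrarily narrow band of such states. It is superfluid if a slow twist of the phase costs energy, and the coefficient of this cost is the stiffness $\rho_s$. A random potential can destroy both kinds of order. The result is a Bose glass, which has no gap and yet has exponentially decaying correlations \cite{GS88,FWGF89}.

This paper asks which phases are possible for one-dimensional bosons with contact interaction in a random potential, when the interaction does not vanish in the thermodynamic limit. Our starting point is the work of Kerner, Pechmann, and Spitzer \cite{KPS19} on the Luttinger--Sy model \cite{LS73}. They proved generalized BEC, and a change of its type, for couplings that tend to zero with the particle number; see also \cite{SYZ12} and, in higher dimensions, \cite{BKPS26}. Stronger interactions rule out condensation into localized states \cite{KP21,BKPS26}. For infinite repulsion the gas maps to free fermions, and exponential decay of correlations is known \cite{KP90,SW16}.

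At fixed finite coupling, Giamarchi and Schulz \cite{GS88} predicted a superfluid and a localized phase with nothing in between. At the transition the Luttinger parameter $K=\pi\sqrt{2\rho_s\kappa}$, where $\kappa$ is the compressibility, should jump from $3/2$ to $0$. The size of the jump at strong disorder has long been debated \cite{AKPR10,PPS14,DLCL17}. We know of no published proof that there is a jump at all, or that a gas without stiffness must be localized. The closest rigorous results concern classical planar models: the discontinuity of the spin-wave stiffness \cite{Ch98} and the dichotomy for height functions of Lammers \cite{La22}; see also \cite{vEL21,DL26}. They rest on ferromagnetic correlation inequalities, which a random chemical potential does not provide.

We prove both statements for the Bose--Hubbard chain, with no smallness assumption. For every coupling, every bounded i.i.d.\ potential and almost every chemical potential, either the gas is exponentially localized and $\rho_s=0$, or $K\ge10^{-3}$, see Theorem~\ref{main}. In the first case there is no BEC of any type, see Corollary~\ref{nobec}. For smooth disorder the exceptional set disappears below an explicit threshold, so that the transition points themselves are covered. They belong to the superfluid phase, have finite positive compressibility, and are discontinuities of $\rho_s$, see Theorem~\ref{jump}.

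The proof writes the gas as a limit of monomer--dimer models, building each site from many two-level systems in the manner of \cite{Gr69}. Switching along alternating paths, as in Heilmann and Lieb \cite{HL72}, then gives sign inequalities and an inequality of Simon--Lieb type \cite{Si80,Li80}. The main step is Theorem~\ref{diffineq}. We apply a symmetry-breaking field that is adapted to the disorder by a nonlinear version of matrix scaling \cite{Sk64}. Stiffness and compressibility become the spatial and temporal variances of one positive kernel. If their product is small, the typical susceptibility grows only slowly as the field is removed. This produces strong barriers, and a short multiscale argument in the spirit of \cite{FS83} turns them into localization.

The results have limitations. The constant $10^{-3}$ is far from the predicted $3/2$. We work on the lattice, and the bound \eqref{SL} is not uniform in the lattice spacing. We classify the phases without locating them, and do not prove that the superfluid alternative occurs for a given distribution. Finally, our stiffness is defined with the thermodynamic limit taken first, see Appendix~\ref{connection}.

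\section{The model}
Let $(V_x)_{x\in\mathbb Z}$ be i.i.d.\ with values in $[0,\sigma]$. The lattice Luttinger--Sy model is the case $V_x\in\{0,\sigma\}$. For $g>0$, $\mu\in\mathbb R$ and a finite interval $\Lambda\subset\mathbb Z$, we consider on the bosonic Fock space
\begin{equation}\label{H}
H_\Lambda:=-\sum_{\substack{x,y\in\Lambda\\|x-y|=1}}a_x^*a_y+\sum_{x\in\Lambda}\Big[(V_x-\mu)n_x+\frac g2n_x(n_x-1)\Big],\qquad n_x=a_x^*a_x .
\end{equation}
We write $N=\sum_xn_x$ and $\Lambda_L=\{1,\dots,L\}$. For $u,v\in[0,\infty)^\Lambda$ put
\[
H_\Lambda(u,v):=H_\Lambda-\sum_x(u_xa_x^*+v_xa_x),\qquad P_\Lambda(u,v):=-\inf\operatorname{Re}\operatorname{spec}H_\Lambda(u,v),
\]
and $P_\Lambda:=P_\Lambda(0,0)$. The interaction grows like $N^2$, so $H_\Lambda(u,v)$ is sectorial with compact resolvent. Its off-diagonal entries in the occupation basis are non-positive. By Perron--Frobenius theory, $P_\Lambda(u,v)$ equals $\lim_{\beta\to\infty}\beta^{-1}\ln\tr e^{-\beta H_\Lambda(u,v)}$, and it is the limit of the Perron eigenvalues of $-H_\Lambda(u,v)$ restricted to $N\le N_0$. Hence it is convex in $\mu$, non-decreasing in $u$, $v$ and the hopping amplitudes, and invariant under diagonal similarity transformations. It is at most the top eigenvalue of the symmetric part of $-H_\Lambda(u,v)$.

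\begin{lemma}\label{density}
Allow symmetric hopping amplitudes $J_{xy}\in[0,2]$ in \eqref{H}. Let $\Psi\ge0$ be a ground state of $H_\Lambda(h,h)$, and put $\Hb:=H_\Lambda(h,h)+P_\Lambda(h,h)$, $\rho_x:=\langle n_x\rangle$, $\phi_x:=\langle a_x\rangle$. If $\max h_x\le1$ or $\max h_x\phi_x\le1$, then
\begin{equation}\label{dens}
\rho_x\le C,\qquad\langle a_x^*\Hb a_x\rangle\le C,\qquad (V_x-\mu)\sqrt{\rho_x}\le\sum_{y=x\pm1}J_{xy}\sqrt{\rho_y}+h_x .
\end{equation}
\end{lemma}
\begin{proof}
Commuting $a_x$ with the Hamiltonian gives
\[
0\le\langle a_x^*\Hb a_x\rangle=\sum_yJ_{xy}\langle a_x^*a_y\rangle+h_x\phi_x-(V_x-\mu)\rho_x-g\langle n_x(n_x-1)\rangle .
\]
We have $\langle a_x^*a_y\rangle\le\sqrt{\rho_x\rho_y}$, $\phi_x\le\sqrt{\rho_x}$ and $\langle n_x^2\rangle\ge\rho_x^2$. At a site where $\rho_x$ is maximal, $g\rho_x^2\le(g+|\mu|+4)\rho_x+\max\{1,\sqrt{\rho_x}\}$. This is the first bound, and the other two follow from the same identity.
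\end{proof}

By the variational principle, changing amplitudes $J_{xy}\in[0,2]$ and fields $h_x\in[0,1]$ changes $P_\Lambda(h,h)$ by at most $C$ times the $\ell^1$-norm of the change. In particular, removing a bond costs at most $C$, so $p(\mu):=\lim_LL^{-1}\E P_{\Lambda_L}$ exists. It is convex. The density $\rho$ is its right derivative, and the \emph{compressibility} $\kappa:=\rho'$ exists for almost every $\mu$.

We define the \emph{stiffness} and the \emph{Luttinger parameter} by
\begin{equation}\label{rhos}
\rho_s:=\inf_{0<\alpha,h\le1}\ \limsup_{L\to\infty}\frac{\E\big[P_{\Lambda_L}(he^{\alpha x},he^{-\alpha x})-P_{\Lambda_L}\big]}{\alpha^2L},\qquad K:=\pi\sqrt{2\rho_s\kappa}\,.
\end{equation}
Conjugation with $e^{\alpha\sum xn_x}$ turns the operator in \eqref{rhos} into one with a uniform field $h$ and hopping amplitudes $e^{\pm\alpha}$. Thus $\rho_s$ is the response to an imaginary twist \cite{HN96} in an infinitesimal symmetry-breaking field. By the next lemma, the infimum is the iterated limit $\lim_{\alpha\to0}\lim_{h\to0}$.

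\begin{lemma}\label{scaling}
Let $h\in(0,\infty)^\Lambda$ and $\lambda(\alpha):=P_\Lambda(h_xe^{\alpha x},h_xe^{-\alpha x})$. Then $\lambda(s\alpha)-\lambda(0)\le s^2[\lambda(\alpha)-\lambda(0)]$ for $0\le s\le1$.
\end{lemma}
\begin{proof}
It suffices to treat the restrictions to $N\le N_0$. These are irreducible matrices $(T_{ij}e^{\alpha d_{ij}})$ with $T$ symmetric and $d$ antisymmetric. Let $l,r$ be the left and right Perron vectors at $\alpha$. Conjugation with $\operatorname{diag}\sqrt{l/r}$ gives a matrix $(T_{ij}e^{\vartheta_{ij}})$, with $\vartheta$ antisymmetric, whose two Perron vectors both equal $\sqrt{lr}$. Hence $(T_{ij}\cosh\vartheta_{ij})$ has top eigenvalue $\lambda(\alpha)$. The matrix at $s\alpha$ is similar to $(T_{ij}e^{s\vartheta_{ij}})$, so $\lambda(s\alpha)$ is at most the top eigenvalue of $(T_{ij}\cosh s\vartheta_{ij})$. Now use $\cosh s\vartheta\le1-s^2+s^2\cosh\vartheta$ and the convexity of the top eigenvalue.
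\end{proof}

If $H_\Lambda$ has a simple ground state, we define its one-particle density matrix and its static Green function by
\[
\gamma_\Lambda(x,y):=\langle a_x^*a_y\rangle,\qquad G_\Lambda(x,y):=\langle a_x\Hb^{-1}a_y^*\rangle+\langle a_y^*\Hb^{-1}a_x\rangle .
\]
Otherwise we set $G_\Lambda:=\infty$. The kernel $G_\Lambda$ is symmetric and non-negative, and we extend it by zero outside $\Lambda$. Let $\Gamma_\Lambda:=1+\max G_\Lambda$, and let $\tau_\Lambda$ be the value of $G_\Lambda$ at the two endpoints of $\Lambda$. We abbreviate $\Gamma_n:=\Gamma_{\Lambda_n}$ and $\tau_n:=\tau_{\Lambda_n}$. The gas is \emph{localized} at $\mu$ if there are $c,C>0$ such that, for all $\Lambda$ and all $x,y\in\Lambda$,
\begin{equation}\label{loc}
\Prob\big(G_\Lambda(x,y)>e^{-cr}\big)\le Ce^{-cr/\ln(r+2)},\qquad r=|x-y| .
\end{equation}

The following inequalities hold for every realization of the potential. They are proved in Appendix~\ref{misc}.

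\begin{theorem}[Correlation inequalities]\label{corr}
\emph{(a)} For $u,v\ge0$ and $\beta<\infty$, the truncated time-ordered correlations of $\tr e^{-\beta H_\Lambda(u,v)}$ at times $s\ne t$ satisfy
\[
\langle a_x(s);a_y(t)\rangle\le0,\qquad\langle a_x^*(s);a_y^*(t)\rangle\le0,\qquad\langle a_x(s);a_y^*(t)\rangle\ge0 .
\]
\emph{(b)} Let $H_\Lambda$ and $H_{\Lambda'}$ have simple ground states, let $I\subset\Lambda\cap\Lambda'$ be an interval, and let $x\in I$. Then
\begin{equation}\label{SL}
G_{\Lambda'}(x,y)\le 1_I(y)G_\Lambda(x,y)+\sum_{\substack{z\in I,\ z'\notin I\\|z-z'|=1}}\big[G_\Lambda(x,z)G_{\Lambda'}(z',y)+G_\Lambda(x,z')G_{\Lambda'}(z,y)\big].
\end{equation}
\end{theorem}

For $\Lambda=I$ the last product vanishes and \eqref{SL} has the usual Simon--Lieb form. We shall also need the case of a reference system $\Lambda$ that is larger than $I$.

Now let $\Lambda=\Lambda_L$ and $h\in(0,\infty)^\Lambda$, so that the ground state $\Psi>0$ of $H_\Lambda(h,h)$ is simple. Put $\psi_x^+:=(a_x^*-\phi_x)\Psi$ and $\psi_x^-:=(a_x-\phi_x)\Psi$. For $t>0$ define
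\[
A^\pm_{xy}(t):=h_xh_y\langle\psi_x^\pm,e^{-t\Hb}\psi_y^\pm\rangle,\qquad B_{xy}(t):=-2h_xh_y\langle\psi_x^+,e^{-t\Hb}\psi_y^-\rangle,
\]
and $m_{xy}:=A^+_{xy}+A^-_{xy}+\frac12(B_{xy}+B_{yx})$. Theorem~\ref{corr}(a) with $\beta\to\infty$, together with $\langle a_xe^{-t\Hb}a_y\rangle\ge0$, gives
\begin{equation}\label{signs}
A^\pm_{xy}\ge0,\qquad0\le B_{xy}\le2\,h_x\phi_x\,h_y\phi_y .
\end{equation}
We also set $\Upsilon(h):=\lambda''(0)/(2L)$, with $\lambda$ from Lemma~\ref{scaling}. Letting $s\to0$ in that lemma and using monotonicity in the fields, we obtain
\begin{equation}\label{ups}
\alpha^2L\,\Upsilon(h)\le P_\Lambda(\bar he^{\alpha x},\bar he^{-\alpha x})-P_\Lambda\qquad\text{whenever }\max_xh_x\le\bar h .
\end{equation}

\begin{lemma}[Sum rules]\label{sum}
We have
\begin{equation}\label{ward}
\sum_y\int_0^\infty m_{xy}\,\ud t=h_x\phi_x,\qquad\sum_{x,y}\int_0^\infty(x-y)^2m_{xy}\,\ud t=2L\,\Upsilon(h).
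\end{equation}
For $\epsilon\in\mathbb R$ and $f\in\mathbb R^\Lambda$, the second derivative at $s=0$ of $P_\Lambda(he^{sf},he^{sf})$, taken at chemical potential $\mu+s\epsilon$, is
\begin{equation}\label{hess}
\sum_{x,y}\int_0^\infty\Big[A^+_{xy}(\epsilon t+f_x+f_y)^2+A^-_{xy}(\epsilon t-f_x-f_y)^2+B_{xy}(\epsilon t+f_x-f_y)^2\Big]\ud t .
\end{equation}
\end{lemma}
\begin{proof}
All vectors are real, and $\Hb^{-1}$ acts on $\Psi^\perp$. With $\xi_x:=\psi_x^++\psi_x^-$ and $\eta_x:=\psi_x^+-\psi_x^-$ we have
\begin{equation}\label{three}
\begin{split}
h_xh_y\langle\eta_x,e^{-t\Hb}\eta_y\rangle&=m_{xy},\\
h_xh_y\langle\xi_x,e^{-t\Hb}\xi_y\rangle&=m_{xy}-B_{xy}-B_{yx},\\
h_xh_y\langle\xi_x,e^{-t\Hb}\eta_y\rangle&=A^+_{xy}-A^-_{xy}+\tfrac12(B_{xy}-B_{yx}).
\end{split}
\end{equation}
Since $[\Hb,N]=\sum h_x(a_x^*-a_x)$, the vector $\eta:=\sum h_x\eta_x$ equals $\Hb N\Psi$. Hence
\[
\langle\eta_x,\Hb^{-1}\eta\rangle=\langle\eta_x,N\Psi\rangle=\tfrac12\langle[N,a_x^*-a_x]\rangle=\phi_x,
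\]
which is the first identity. Second-order perturbation theory gives $L\Upsilon=\sum_xh_x\phi_xx^2-\sum_{x,y}xy\int m_{xy}\,\ud t$, and the second identity follows from the first.

Likewise, the derivative in the last claim equals
\begin{equation}\label{pert}
2\sum_xh_x\phi_xf_x^2+2\langle\zeta,\Hb^{-1}\zeta\rangle,\qquad\zeta:=\epsilon\Hb^{-1}\eta+\sum_xh_xf_x\xi_x .
\end{equation}
Write the first term as $\sum_{x,y}\int m_{xy}(f_x^2+f_y^2)\,\ud t$. In the second, insert $\Hb^{-j-1}=\frac1{j!}\int t^je^{-t\Hb}\ud t$ and \eqref{three}. After symmetrization in $x,y$, the coefficients of $A^\pm_{xy}$ and $B_{xy}$ are the squares in \eqref{hess}.
\end{proof}

In a random potential the response to a uniform field is dominated by rare resonant sites. We therefore choose the field so that $h_x\phi_x$ is constant. For $0<\delta\le1$ let
\begin{equation}\label{F}
F_\Lambda(\delta):=\min_{h\in(0,\infty)^\Lambda}\Big[P_\Lambda(h,h)-2\delta\sum_x\ln h_x\Big].
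\end{equation}

\begin{lemma}[Balanced field]\label{balanced}
There is a unique minimizer in \eqref{F}. It depends smoothly on $\delta$, $\mu$ and $V$, and
\[
h_x\phi_x=\delta,\qquad c\delta\le h_x\le C\sqrt\delta,\qquad|F_\Lambda(\delta)-P_\Lambda|\le C|\Lambda|\sqrt\delta .
\]
\end{lemma}
\begin{proof}
By \eqref{pert} with $\epsilon=0$, the functional has a positive definite Hessian in $\theta_x=\ln h_x$. It is coercive, since a coherent trial state gives $P_\Lambda(h,h)\ge2\sum h_x-C|\Lambda|$. So there is a unique, smooth minimizer, and it solves $h_x\phi_x=\delta$. Lemma~\ref{density} gives $\phi_x\le C$, hence $h_x\ge c\delta$.

By \eqref{signs} and \eqref{ward}, $\phi_x\ge h_x\langle\eta_x,\Hb^{-1}\eta_x\rangle$. With $X=a_x+a_x^*$ we have $\langle\eta_x,\xi_x\rangle=1$ and
\[
\langle\xi_x,\Hb\xi_x\rangle=\tfrac12\langle[X,[\Hb,X]]\rangle=V_x-\mu+2g\rho_x-g\langle a_x^2\rangle\le C .
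\]
The Cauchy--Schwarz inequality yields $\phi_x\ge ch_x$, that is, $h_x\le C\sqrt\delta$. The last bound follows from these and from $0\le P_\Lambda(h,h)-P_\Lambda\le2\delta|\Lambda|$.
\end{proof}

For the balanced field on $\Lambda_L$ we define
\[
\Phi_L(\delta):=\frac1L\sum_x\ln\frac{\phi_x}{h_x},\qquad\Upsilon_L(\delta):=\Upsilon(h),\qquad\kappa_L(\delta):=\frac1L\partial_\mu^2F_{\Lambda_L}(\delta).
\]
Thus $\Phi_L$ is the logarithm of a typical susceptibility. The next theorem is the core of the paper.

\begin{theorem}[A differential inequality]\label{diffineq}
We have $\kappa_L(\delta)\ge0$, and for all $R,T>0$
\begin{equation}\label{di}
0\le-\frac\delta2\,\Phi_L'(\delta)\le2\delta T(2R+1)+1_{\{R<L\}}\frac{2\Upsilon_L(\delta)}{\delta R^2}+\frac{\kappa_L(\delta)}{\delta T^2}\,.
\end{equation}
\end{theorem}
\begin{proof}
The matrix $S_{xy}:=\delta^{-1}h_xh_y\langle\xi_x,\Hb^{-1}\xi_y\rangle$ is positive semidefinite. By \eqref{signs}, \eqref{ward} and \eqref{three}, $\sum_y|S_{xy}|\le1$. Therefore $0\le S\le1$, and
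\[
\frac1L\langle\mathbf1,S\mathbf1\rangle=1-2q,\qquad q:=\frac1{\delta L}\sum_{x,y}\int_0^\infty B_{xy}\,\ud t .
\]
By \eqref{pert}, the Hessian of $P_\Lambda$ in $\theta$ is $2\delta(1+S)$. Differentiating the equations $\partial_{\theta_x}P_\Lambda=2\delta$ gives $\delta\,\partial_\delta\theta=(1+S)^{-1}\mathbf1$. Now $\Phi_L=\ln\delta-\frac2L\sum\theta_x$, and $\frac12\le\frac1{1+s}\le1-\frac s2$ on $[0,1]$. Hence $0\le-\delta\Phi_L'\le2q$.

It remains to bound $q$. Since $F_\Lambda$ is a minimum over $\theta$, the number $L\kappa_L(\delta)$ is the minimum over $f$ of \eqref{hess} with $\epsilon=1$. For the minimizing $f$, we get from \eqref{signs} and \eqref{ward}
\[
\sum_{x,y}\int B_{xy}(t+f_x-f_y)^2\,\ud t\le L\kappa_L(\delta),\qquad\sum_{x,y}\int B_{xy}(x-y)^2\,\ud t\le2L\Upsilon_L(\delta).
\]
By Chebyshev's inequality, the regions $|t+f_x-f_y|>T$ and $|x-y|>R$ contribute to $q$ at most the last two terms of \eqref{di}. In the remaining region we use $B_{xy}\le2\delta^2$. For the pairs $(x,y)$ and $(y,x)$ together, the admissible times $t>0$ have total length $2T$. So this region contributes at most $2\delta T(2R+1)$.
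\end{proof}

To apply \eqref{di} we must compare $\kappa_L(\delta)$ with $\kappa$. Put $\delta_L:=e^{-\sqrt{\ln L}}$, $w_L(\delta):=\min\{1,(\delta L^2)^{1/3}\}$, and
\[
W_L:=\int_0^{\delta_L}w_L(\delta)\frac{\ud\delta}\delta=(2+o(1))\ln L,\qquad\bar\kappa_L:=\frac1{W_L}\int_0^{\delta_L}\E[\kappa_L(\delta)]\,w_L(\delta)\frac{\ud\delta}\delta\,.
\]
We call $\mu$ \emph{regular} if $\kappa(\mu)$ exists and is finite, and
\begin{equation}\label{reg}
\liminf_{L\to\infty}\bar\kappa_L\le\kappa,\qquad\sup_nn^{-3}\,\E\Gamma_n^{1/2}<\infty .
\end{equation}
For regular $\mu$, almost surely every $H_\Lambda$ has a simple ground state. We call the disorder \emph{smooth} if $V_x$ has a density $\nu\in C^2(\mathbb R)$ with $\int(\nu'^2+\nu''^2)/\nu<\infty$ and $\sigma=\max\operatorname{supp}\nu$. An example is $\nu(v)\propto v^4(\sigma-v)^4$ on $[0,\sigma]$. The following is proved in Appendix~\ref{misc}.

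\begin{theorem}\label{regular}
\emph{(a)} Lebesgue-almost every $\mu$ is regular.

\emph{(b)} For smooth disorder, every $\mu<\sigma-2$ is regular, and $p\in C^2(-\infty,\sigma-2)$.
\end{theorem}

We close this section with a finite-volume criterion.

\begin{lemma}\label{criterion}
For regular $\mu$ there is an $n_*$ with the following property. If $\E\tau_n^{1/8}\le1/n$ for some $n\ge n_*$, then the gas is localized at $\mu$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the union of adjacent intervals $I,I'$. Apply \eqref{SL} from the outer end of $I$ with reference system $I$, and then from the outer end of $I'$ with reference system $I'$. This gives $\tau_\Lambda\le\tau_I\tau_{I'}\Gamma_\Lambda$. By iteration, $\tau_{2^jn}$ is bounded by a product over $j+1$ levels. Level $0$ consists of $2^j$ independent copies of $\tau_n$, and level $i\ge1$ of $2^{j-i}$ independent copies of $\Gamma_{2^in}$. H\"older's inequality over the levels yields
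\[
(j+1)\ln\E\tau_{2^jn}^{1/(8j+8)}\le2^j\Big[\ln\E\tau_n^{1/8}+\sum_{i\ge1}2^{-i}\ln\E\Gamma_{2^in}^{1/8}\Big].
\]
By \eqref{reg}, the bracket is at most $-\ln n+\frac34\ln n+C$, which is below $-1$ if $n_*$ is large. Markov's inequality and \eqref{reg} then give
\begin{equation}\label{tails}
\Prob\big(\tau_{2^jn}>e^{-4\cdot2^j}\big)\le e^{-2^j/(2j+2)},\qquad\Prob\big(\Gamma_I>e^{2^j}\big)\le C|I|^3e^{-2^j/2}.
\end{equation}

Now let $x,y\in\Lambda$ with $r=|x-y|>n$. Put $I_j:=\Lambda\cap[x-2^jn,x+2^jn]$, and let $j_0$ be maximal with $2^{j_0}n<r$. By \eqref{SL},
\[
G_{I_{j+1}}(x,y)\le G_{I_j}(x,y)+\Gamma_{I_{j+1}}\sum_\pm G_{I_j}(x,x\pm2^jn).
\]
Again by \eqref{SL}, $G_{I_j}(x,x+2^jn)\le\tau_{[x+1,x+2^jn]}\Gamma_{I_j}$, and similarly on the left. We sum over $j\ge j_0$, noting that $G_{I_{j_0}}(x,y)=0$ and that $I_j=\Lambda$ for large $j$. By \eqref{tails}, outside an event of probability $Ce^{-cr/\ln(r+2)}$,
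\[
G_\Lambda(x,y)\le\sum_{j\ge j_0}2e^{-2\cdot2^j}\le4e^{-r/n}.
\]
After adjusting the constants, this is \eqref{loc}.
\end{proof}

\section{Main results}
\begin{theorem}[Dichotomy]\label{main}
Let $g>0$, and let the potential be bounded and i.i.d. For every regular $\mu$, hence for almost every $\mu\in\mathbb R$, exactly one of the following holds.
\begin{itemize}
\item[\emph{(I)}] \emph{Insulator:} $\rho_s=0$, and the gas is localized in the sense of \eqref{loc}.
\item[\emph{(II)}] \emph{Superfluid:} $K=\pi\sqrt{2\rho_s\kappa}\ge10^{-3}$, and $\E\tau_n^{1/8}>1/n$ for all but finitely many $n$.
\end{itemize}
\end{theorem}
\begin{proof}
Steps 1--3 show that $K<10^{-3}$ implies localization. Step 4 shows that localization implies $\rho_s=0$. Together with Lemma~\ref{criterion}, these two facts give the theorem.

\emph{Step 1: the typical susceptibility.} Assume $K<10^{-3}$, and choose $s_0>2\rho_s$ and $k_0>\kappa$ with $\pi\sqrt{s_0k_0}<10^{-3}$. By Lemma~\ref{balanced}, the balanced fields with $\delta\le\delta_L$ tend to zero uniformly as $L\to\infty$. So \eqref{rhos} and \eqref{ups} give $2\E\Upsilon_L(\delta)\le s_0$ for all $\delta\le\delta_L$ and all large $L$. By \eqref{reg} there are arbitrarily large $L$ with $\bar\kappa_L\le k_0$. We consider only such $L$.

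For $L^{-2}\le\delta\le\delta_L$ take $R^2=40s_0/\delta$ and $T^2=40k_0/\delta$ in \eqref{di}. Then
\[
-\frac\delta2\E\Phi_L'\le160\sqrt{s_0k_0}+2\sqrt{40k_0\delta}+\frac1{40}+\frac{\E\kappa_L(\delta)}{40k_0}\le0.077+\frac{\E\kappa_L(\delta)}{40k_0}\,.
\]
For $\delta<L^{-2}$ take $R=L$ and $T^2=40k_0/(\delta w_L)$. Then
\[
-\frac\delta2\E\Phi_L'\le w_L(\delta)\Big[6\sqrt{40k_0}+\frac{\E\kappa_L(\delta)}{40k_0}\Big].
\]
Also $\Phi_L(\delta_L)\le\ln(C/\delta_L)=o(\ln L)$, because $\phi_x/h_x=\phi_x^2/\delta$. Integration gives, for the monotone limit $\Phi_L(0):=\lim_{\delta\searrow0}\Phi_L(\delta)$,
\[
\E\Phi_L(0)\le\Big(4\cdot0.077+\frac4{40}+o(1)\Big)\ln L\le0.42\ln L .
\]
Lemma~\ref{balanced} gives $\Phi_L\ge-C$. By Markov's inequality, for large $L$,
\begin{equation}\label{good}
\Prob\big(\Phi_L(0)\le0.44\ln L\big)\ge0.04 .
\end{equation}

\emph{Step 2: barriers.} Write $G=G_{\Lambda_L}$. As $\delta\to0$, perturbation theory gives $\phi=Gh+O(|h|^2)$. Along a subsequence, $h/\sqrt\delta$ converges to a vector $\hat h$ with $0<\hat h_x\le C$ and
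\begin{equation}\label{sink}
\sum_y\hat h_xG(x,y)\hat h_y=1,\qquad\frac1L\sum_x\ln\hat h_x^{-2}=\Phi_L(0).
\end{equation}
On the event in \eqref{good}, at most $0.4895L$ sites have $\hat h_x^{-2}>L^{0.9}$, if $L$ is large. Hence at least $L/100$ of the disjoint bonds $\{2j-1,2j\}$ contain no such site. We call these bonds good.

For bonds $b,b'$ put $G(b,b'):=\sum_{x\in b,\,y\in b'}G(x,y)$. If $b$ is good, \eqref{sink} gives $\sum_{b'\text{ good}}G(b,b')\le2L^{0.9}$. So at most $8L^{0.9}$ good bonds $b'$ have $G(b,b')>1/4$. Put $\ell:=\lfloor L^{0.1}/2000\rfloor$. Choosing greedily, we find disjoint bonds $b_{-\ell}<\dots<b_\ell$ with
\begin{equation}\label{barrier}
G(b_i,b_j)\le1/4\qquad(i\ne j).
\end{equation}
We call an interval of length $L$ a \emph{barrier} if its own Green function admits such bonds. This event depends only on the potential in the interval, and it has probability at least $0.04$.

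\emph{Step 3: localization.} Let $n=L^2$ and divide $\Lambda_n$ into $L$ blocks of length $L$. With probability at least $1-0.96^L$, some block $\Lambda$ is a barrier. Put $M_i:=\max_{x\in b_i}G_{\Lambda_n}(x,n)$. For $|i|<\ell$, apply \eqref{SL} with reference system $\Lambda$, with $\Lambda'=\Lambda_n$, and with the interval $I$ whose two boundary bonds are $b_{i-1}$ and $b_{i+1}$. By \eqref{barrier},
\[
M_i\le\tfrac12\max\{M_{i-1},M_{i+1}\},\qquad\text{hence}\qquad M_0\le2^{-\ell}\Gamma_n .
\]
If $b_0=\{z,z+1\}$, then \eqref{SL} with reference system $\Lambda_z$ gives $\tau_n\le\tau_zM_0\le2^{-\ell}\Gamma_*^2$, where $\Gamma_*:=\max_{z\le n}\Gamma_z$. In any case $\tau_n\le\Gamma_*^2$. By \eqref{reg}, $\E\Gamma_*^{1/2}\le Cn^4$. The Cauchy--Schwarz inequality now yields
\[
\E\tau_n^{1/8}\le Cn^2\big(2^{-\ell/4}+0.96^L\big)^{1/2}\le1/n
\]
for large $L$. By Lemma~\ref{criterion}, the gas is localized.

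\emph{Step 4: localization implies $\rho_s=0$.} Let $Z(u,v):=\tr e^{-\beta H_\Lambda(u,v)}$. By Theorem~\ref{corr}(a), all second derivatives $\partial_{u_x}\partial_{u_y}\ln Z$ and $\partial_{v_x}\partial_{v_y}\ln Z$ are non-positive. Particle number conservation gives $Z(u,0)=Z(0,v)=Z(0,0)$. Hence $\ln[Z(u,v)/Z(0,0)]$ is subadditive over the components of $u$, and over those of $v$. Letting $\beta\to\infty$,
\begin{equation}\label{pairs}
P_\Lambda(u,v)-P_\Lambda\le\sum_{x,y}\Pi_{xy},\qquad\Pi_{xy}:=P_\Lambda(u_x1_{\{x\}},v_y1_{\{y\}})-P_\Lambda .
\end{equation}
Take $u_x=he^{\alpha x}$ and $v_y=he^{-\alpha y}$ with $\alpha,h\le1$, and let $r=|x-y|$. We claim
\[
\Pi_{xy}\le e^{\alpha r}G_\Lambda(x,y),\qquad\Pi_{xy}\le C(1+r),\qquad\Pi_{xy}\le Che^{\alpha r/2}\ \text{ if }he^{\alpha r/2}\le1 .
\]
For the first bound, note that $\ln Z$ is concave in $u_x$. Its derivative at $u_x=0$ is exactly linear in $v_y$, since one creation must be matched by one annihilation. After division by $\beta$, the coefficient tends to $G_\Lambda(x,y)$. Thus $\Pi_{xy}\le u_xv_yG_\Lambda(x,y)$. For the second bound, conjugate so that both sources equal $h$ and the $r$ bonds between them have amplitudes $e^{\pm\alpha}$. For the third, conjugate so that both sources equal $\sqrt{u_xv_y}$. In both cases pass to the symmetric part and use the remark after Lemma~\ref{density}.

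Fix $\alpha<c$, with $c$ from \eqref{loc}. The first two bounds give
\[
\E\Pi_{xy}\le e^{(\alpha-c)r}+C(1+r)e^{-cr/\ln(r+2)},
\]
which is summable in $r$. By the third, $\E\Pi_{xy}\to0$ as $h\to0$ for each fixed $r$, uniformly in $\Lambda$, $x$ and $y$. Dominated convergence in \eqref{pairs} shows that $\rho_s=0$.
\end{proof}

In particular, a gas with $\rho_s=0$ or $\kappa=0$ at a regular $\mu$ is exponentially localized. The next result concerns the notions of condensation studied in \cite{KPS19}.

\begin{cor}[Absence of BEC]\label{nobec}
In case \emph{(I)}, the bound \eqref{loc} also holds for $\gamma_\Lambda$. Almost surely, $\|\gamma_{\Lambda_L}\|\le C(\ln L)^2$ for all but finitely many $L$. Moreover, $\E\tr(Q\gamma_{\Lambda_L})\le C\sqrt\epsilon\,L$ for every random orthogonal projection $Q$ of rank at most $\epsilon L$.
\end{cor}
\begin{proof}
The function $t\mapsto\langle a_x^*e^{-t\Hb}a_y\rangle$ is non-negative, and it is $C$-Lipschitz by \eqref{dens}. Its integral is at most $G_\Lambda(x,y)$. Hence $\gamma_\Lambda(x,y)^2\le2CG_\Lambda(x,y)$, which proves the first claim. The second follows from $\gamma_\Lambda(x,y)\le C$, the Borel--Cantelli lemma applied to the pairs with $|x-y|\ge(\ln L)^2$, and Schur's test. Finally, $\E\tr\gamma_{\Lambda_L}^2\le CL$, and the third claim follows from the Cauchy--Schwarz inequality.
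\end{proof}

An energy band of width $\epsilon$ at the bottom of the one-particle spectrum contains at most $C\sqrt\epsilon\,L+1$ states. So in case (I) the mean occupation per site of such a band vanishes as $L\to\infty$ and then $\epsilon\to0$. There is no condensation of type I, II or III.

\begin{theorem}[Jump of the stiffness]\label{jump}
Let the disorder be smooth. Then the dichotomy of Theorem~\ref{main} holds for every $\mu<\sigma-2$, and $\kappa$ is continuous on $(-\infty,\sigma-2)$. The set $\mathcal S$ on which \emph{(II)} holds is closed in this interval. At each of its boundary points $\mu_c$ in this interval,
\[
0<\kappa(\mu_c)<\infty,\qquad\rho_s(\mu_c)\ge\frac{10^{-6}}{2\pi^2\kappa(\mu_c)}\,,
\]
whereas $\rho_s=0$ outside $\mathcal S$. Thus $\rho_s$ is discontinuous at $\mu_c$.
\end{theorem}
\begin{proof}
The first two claims follow from Theorems~\ref{regular}(b) and~\ref{main}. For $\alpha,h\le1$, the functions $\mu\mapsto L^{-1}\E P_{\Lambda_L}(he^{\alpha x},he^{-\alpha x})$ are convex. They are locally bounded uniformly in $L$, as one sees from the symmetric part with amplitudes $\cosh\alpha$. Hence they are locally equi-Lipschitz, and the upper limit in \eqref{rhos} is continuous in $\mu$. So $\rho_s$ is upper semicontinuous. Since $\kappa$ is continuous, $\mathcal S=\{K\ge10^{-3}\}$ is closed. The remaining claims are (II) at $\mu_c$ and (I) outside $\mathcal S$.
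\end{proof}

\begin{remark}
The same symmetric part gives $P_{\Lambda_L}(he^{\alpha x},he^{-\alpha x})\le P_{\Lambda_L}|_{\mu+2\cosh\alpha-2}+CLh$. Hence $\rho_s\le\rho<\infty$. For smooth disorder, $\rho$ is continuous and becomes positive at $\mu_0=\min\operatorname{supp}\nu-2$. Therefore $K\to0$ as $\mu\searrow\mu_0$, and case \emph{(I)} occurs on an interval of positive densities.
\end{remark}

\appendix
\section{Notation}
The letters $c,C$ denote positive constants that may change from line to line. They depend on $g$, on the law of $V_x$, and on a compact interval containing $\mu$. Once \eqref{reg} has been used, they may depend on $\mu$ itself. They never depend on $\Lambda$, on $\delta$, or on the realization of the potential. We write $\langle\,\cdot\,\rangle$ for the expectation in the state under discussion, $\langle X;Y\rangle=\langle XY\rangle-\langle X\rangle\langle Y\rangle$, and $\mathbf1=(1,\dots,1)$.

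\section{On the connection to the stiffness of \cite{SW16}}\label{connection}
Seiringer and Warzel define the stiffness through a real twist of the boundary condition on a ring. The twist per unit length is then of order $1/L$. In \eqref{rhos} it is kept fixed as $L\to\infty$, and an infinitesimal field takes the place of the ring, as in Bogoliubov's quasi-averages. The two definitions are expected to agree, but we do not prove this.

Theorem~\ref{main} does hold for a stiffness defined by real twists. By analyticity in $\alpha$, multiplying the field $h_x$ by the phase $e^{i\alpha x}$ raises the ground-state energy by $\alpha^2L\Upsilon(h)+o(\alpha^2)$. Put
\[
\rho_s':=\limsup_{L\to\infty}\ \sup_{\delta\le\delta_L}\E\Upsilon_L(\delta).
\]
Then $0\le\rho_s'\le\rho_s$ by \eqref{ups}, and Step 1 uses only $s_0>2\rho_s'$. Hence both alternatives remain true with $\rho_s'$ in place of $\rho_s$.

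\section{Miscellaneous results}\label{misc}
\begin{proof}[Proof of Theorem~\ref{corr}]
\emph{Matchings.} Consider a finite bipartite graph, coloured black and white, with non-negative weights on edges and vertices. The weight of a matching is the product of the weights of its edges and of its uncovered vertices. Let $Z(p,q,\dots)$ be the total weight of the matchings after deleting the vertices $p,q,\dots$. Then \cite{HL72}
\begin{equation}\label{HL}
Z(p,q)Z\le Z(p)Z(q)\ \text{ for }p,q\text{ of equal colour},\qquad Z(p,q)Z\ge Z(p)Z(q)\ \text{ otherwise}.
\end{equation}
Indeed, superpose two matchings counted by the product that is claimed to be smaller. By parity, the alternating path that starts at $q$ does not contain $p$. Exchanging the two configurations on this path is a weight-preserving injection into the pairs counted by the other product.

Next take two such graphs $\mathcal G,\mathcal G'$ with zero vertex weights, which induce the same weighted graph on a vertex set $U$. Let $p\in U$ be white, and let $q$ be a black vertex of $\mathcal G'$. Let $\mathcal E$ consist of the edges of $\mathcal G'$ that have only their black end in $U$, and the edges of $\mathcal G$ that have only their white end in $U$. Write $b_e$, $w_e$ and $\omega_e$ for the black end, the white end and the weight of $e$. We claim
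\begin{equation}\label{switch}
Z\,Z'(p,q)\le1_U(q)\,Z(p,q)Z'+\sum_{e\in\mathcal E}\omega_e\,Z(p,b_e)\,Z'(w_e,q).
\end{equation}
Let $\mathcal M$ and $\mathcal M'$ be perfect matchings of $\mathcal G$ and of $\mathcal G'-\{p,q\}$. Starting at $p$, follow edges of $\mathcal M$ and $\mathcal M'$ alternately. The path is self-avoiding. It goes from white to black along $\mathcal M$, and from black to white along $\mathcal M'$. So it either ends at $q$ without leaving $U$, or first leaves $U$ along some $e\in\mathcal E$.

In the first case, exchange all its edges between the two matchings. This gives a pair counted by $Z(p,q)Z'$. In the second case, exchange the edges that precede $e$, and delete $e$. The new matchings miss exactly $\{p,b_e\}$ and $\{w_e,q\}$, respectively. All exchanged edges lie in $U$, so only the factor $\omega_e$ is lost. Given $e$, the path can be read off from the new pair, so the map is injective. This proves \eqref{switch}.

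\emph{Hard-core bosons.} On a finite set of orbitals, consider
\[
H=-\sum_{i\ne j}t_{ij}b_i^*b_j+\sum_i\big(e_ib_i^*b_i-u_ib_i^*-v_ib_i\big),\qquad t_{ij},u_i,v_i\ge0,
\]
with hard-core operators $b_i$. Let $\epsilon=\beta/n$. For each orbital $i$ and each $s\in\mathbb Z/n\mathbb Z$, take a black vertex $(i,s)^\bullet$ of weight $\epsilon u_i$ and a white vertex $(i,s)^\circ$ of weight $\epsilon v_i$. Join them by an edge of weight $1$, whose presence means that $i$ is empty at time $s\epsilon$. Join $(j,s)^\circ$ to $(i,s+1)^\bullet$ by an edge of weight $e^{-\epsilon e_i}$ if $i=j$, and $\epsilon t_{ij}$ otherwise.

Then $Z=\tr\mathcal T^n$ with a transfer matrix $\mathcal T=1-\epsilon H+O(\epsilon^2)$. Deleting $(i,s)^\bullet$ or $(i,s)^\circ$ inserts $b_i^*$ or $b_i$, up to $O(\epsilon)$. As $n\to\infty$, \eqref{HL} becomes (a) for the operators $b_i$.

For (b), set $u=v=0$ and let $U$ consist of all vertices over a given set of orbitals. The edges in $\mathcal E$ are then hopping edges, and the sum in \eqref{switch} is a Riemann sum in time. We let $n\to\infty$ and integrate over the time of $q$. This gives the analogue of \eqref{SL} for the kernel $\int_0^\beta\langle b_i(t)b_j^*(0)\rangle\,\ud t$, with each boundary pair weighted by its amplitude $t_{ij}$.

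\emph{Contact interaction.} Give each site $M$ orbitals. In $H_\Lambda(u,v)$, replace $a_x$ by $\tilde a_x:=M^{-1/2}\sum_ib_{x,i}$ and $n_x$ by $\sum_ib_{x,i}^*b_{x,i}$. Replace the interaction by
\[
\frac{gM}2(n_x-\tilde a_x^*\tilde a_x)=\frac g2(M-1)n_x-\frac g2\sum_{i\ne j}b_{x,i}^*b_{x,j}.
\]
This is a hard-core model of the above form. Summing over orbitals gives (a) and the finite-$\beta$ form of (b) for the operators $\tilde a_x$.

The space of one site splits into representations of spin $M/2-k$, each with multiplicity at most $M^k$. In such a representation $n_x=k+j$ with $0\le j\le M-2k$. The operator $\tilde a_x$ lowers $j$ with matrix element $[j(M-2k-j+1)/M]^{1/2}\le\sqrt j$, and the interaction equals $\frac g2[j(j-1)+2kj+Mk]$.

Expand all traces in the off-diagonal terms; the expansion has non-negative summands. The sector in which all $k_x$ vanish increases to the Bose--Hubbard trace as $M\to\infty$. The other sectors together contribute at most this trace times
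\[
\sum_{k\ne0}\big(Me^{-\beta(gM/2-\mu)}\big)^{\sum_xk_x},
\]
which tends to zero. This proves (a). Finally, $\int_0^\beta\langle a_x(t)a_y^*(0)\rangle\,\ud t\to G_\Lambda(x,y)$ as $\beta\to\infty$ if the ground state is simple, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}(a)]
The ground-state particle number $N_n(\mu)$ of $H_{\Lambda_n}$ is non-decreasing and integer-valued. It is at most $Cn$ on compact intervals, by Lemma~\ref{density}. Let $\Delta_n$ be the minimum of $1$ and the distance from $\mu$ to the jumps of $N_n$. Each particle sector has a simple ground state, and $\Hb\ge\Delta_n$ on the sectors $N_n\pm1$. Hence
\begin{equation}\label{gap}
\Gamma_n\le C/\Delta_n .
\end{equation}
On a compact interval we therefore have $\int\Gamma_n^{1/2}\ud\mu\le Cn$. So $\sum_nn^{-3}\E\Gamma_n^{1/2}<\infty$ for almost every $\mu$.

The functions $L^{-1}\E F_{\Lambda_L}(\delta)$ are convex in $\mu$. By Lemma~\ref{balanced} they converge to $p$, uniformly in $\delta\le\delta_L$. Convexity and Fatou's lemma give
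\[
\int_{\mu_1}^{\mu_2}\liminf_L\bar\kappa_L\,\ud\mu\le\limsup_L\int_{\mu_1}^{\mu_2}\bar\kappa_L\,\ud\mu\le\rho(\mu_2)-\rho(\mu_1)
\]
at continuity points $\mu_1<\mu_2$ of $\rho$. Lebesgue's differentiation theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}(b)]
We trade a shift of $\mu$ for a shift of the disorder, an idea familiar from \cite{AW90}. Let $\mu$ range over a compact subset of $(-\infty,\sigma-2)$, and let $\delta\ge0$ be small, with $F_\Lambda(0):=P_\Lambda$. Since $F_\Lambda$ depends only on $V-\mu$,
\[
D_n(\delta):=\partial_\mu^2\,\E F_{\Lambda_n}(\delta)=\E\big[F_{\Lambda_n}(\delta)\,\Sigma_{\Lambda_n}\big],\qquad\Sigma_\Lambda:=\sum_{x\ne y}\frac{\nu'}\nu(V_x)\frac{\nu'}\nu(V_y)+\sum_x\frac{\nu''}\nu(V_x),
\]
where $x,y$ range over $\Lambda$. The summands are centred, and orthogonal for distinct sets $\{x,y\}$. Hence $\|\Sigma_\Lambda\|_2\le C|\Lambda|$ and $\E[\Sigma_\Lambda\mid V|_I]=\Sigma_I$ for $I\subset\Lambda$. We claim
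\begin{equation}\label{additive}
|D_{n+n'}(\delta)-D_n(\delta)-D_{n'}(\delta)|\le C(n+n')^{1-c}+C\delta(n+n').
\end{equation}

Let $\Theta$ be the decrease of $F_\Lambda$, $\Lambda=\Lambda_{n+n'}$, when the bond $\{n,n+1\}$ is removed. The left side of \eqref{additive} is $|\E[\Theta\Sigma_\Lambda]|$. Removing any bond $\{z,z+1\}$ lowers $F_\Lambda$ by a non-negative amount that is at most $2\sqrt{\rho_z\rho_{z+1}}$. Here the densities belong to the uncut system in the balanced field of the cut one, and this field is at most $C\sqrt\delta$. In particular, $0\le\Theta\le C$.

Fix $\epsilon>0$ and $\sigma'<\sigma$ with $\sigma'-\mu\ge2+2\epsilon$ on our compact set. Where $V_x\ge\sigma'$, \eqref{dens} gives
\[
\sqrt{\rho_x}\le(1+\epsilon)^{-1}\max_\pm\sqrt{\rho_{x\pm1}}+C\sqrt\delta .
\]
So removing the central bond of a run of $2j+2$ such sites costs at most $C(1+\epsilon)^{-2j}+C\delta$. Put $R=(n+n')^{1/2}$ and $j=\lfloor c\ln R\rfloor$ with $c$ small. A stretch of length $R$ contains such a run, except with probability $Ce^{-R^{1/3}}$.

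On each side of $\{n,n+1\}$ on which $\Lambda$ extends farther than $R$, remove the central bond of the nearest run within distance $R$. Let $\Theta_R$ be the value of $\Theta$ after these removals, and set $\Theta_R:=0$ if a required run is missing. Then $\Theta_R$ is bounded and depends only on the potential within distance $R$ of the bond. Moreover, $\|\Theta-\Theta_R\|_2\le C(R^{-c}+\delta)$. Hence
\[
|\E[\Theta\Sigma_\Lambda]|\le CR+C(R^{-c}+\delta)(n+n'),
\]
which proves \eqref{additive}.

Now fix $n$ and let $L\ge n$. Split off fewer than $n$ sites from $\Lambda_L$, and bisect the rest repeatedly at multiples of $n$. We sum \eqref{additive} over the at most $C\ln L$ levels. We also use $|D_{n'}|\le Cn^2$ for $n'\le n$ and $|D_n(\delta)-D_n(0)|\le Cn^2\sqrt\delta$, which follow from Lemma~\ref{balanced}. The result is
\[
\Big|\frac{D_L(\delta)}L-\frac{D_n(0)}n\Big|\le C\Big(n^{-c}+\frac{n^2}L+\delta\ln L+n\sqrt\delta\Big).
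\]
For $\delta=0$ this shows that the continuous functions $D_n(0)/n$ converge uniformly in $\mu$. So $p\in C^2$, and their limit is $\kappa$. For $0<\delta\le\delta_L$ it shows that $\E\kappa_L(\delta)\to\kappa$ uniformly, hence $\bar\kappa_L\to\kappa$. Finally, for small $t>0$,
\[
\Prob(\Delta_n\le t)\le\E[N_n(\mu+2t)-N_n(\mu-2t)]=\int_{\mu-2t}^{\mu+2t}D_n(0)\,\ud\mu'\le Cnt .
\]
With \eqref{gap}, this gives $\E\Gamma_n^{1/2}\le C\sqrt n$.
\end{proof}

\end{document}
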